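\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\AF}{\mathrm{AF}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\BCS}{\mathrm{BCS}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{\langle\!\langle #1\rangle\!\rangle}

\title[Antiferromagnetic order at weak coupling]{Antiferromagnetic order and its universality in the weakly coupled Hubbard model on the Bethe lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the half-filled repulsive Hubbard model on the Bethe lattice of any fixed coordination number $z\geq 3$, defined as the limit of finite regular bipartite graphs of large girth. We prove that the full many-body model orders antiferromagnetically for every sufficiently small coupling $U>0$. Its N\'eel temperature is asymptotic to the Hartree--Fock value times an explicit constant $q_z<1$. The ratio of the order parameter to the N\'eel temperature converges to the universal function of BCS theory. Thus Hartree--Fock theory misses the energy scale by a finite factor even as $U\to0$, whereas its prediction of universality is correct.
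\end{abstract}

\maketitle

\section{Introduction}
According to Hartree--Fock theory, the half-filled Hubbard model on a bipartite lattice is an antiferromagnet at arbitrarily weak coupling $U>0$, provided that the density of states does not vanish at the Fermi level. Langmann and Lenells \cite{LL} worked out this prediction for the anisotropic cubic lattice. They determined the exponentially small mean-field N\'eel temperature, and they showed that in three dimensions the gap ratio tends to the universal function of Bardeen--Cooper--Schrieffer (BCS) theory.

One would like to know which of these statements hold for the Hubbard model itself. The first obstacle is to show that there is any order at all: the known convergent expansions for fermions with a Fermi surface stop above the expected transition, see \cite{S} for a review. In this paper, we settle the question on the Bethe lattice of arbitrary fixed coordination number $z\geq3$. No mean-field approximation is made and $z$ is not sent to infinity. The case $z=6$ is the universal cover of the cubic lattice. Our proof uses the exponential growth of the tree, and the problem on the cubic lattice itself remains open.

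\subsection{The model}
Fix $z\geq3$, let $b=z-1$, and choose units such that the hopping parameter is $t=b^{-1/2}$. Let $X$ be a finite $z$-regular bipartite graph with adjacency matrix $\mathsf A$, and let $e_x=\pm1$ indicate the sublattice of $x$. The Hamiltonian in a staggered field $h$ is
\begin{align}\label{H}
H=-t\sum_{x,y,\sigma}\mathsf A_{xy}c^\dagger_{x\sigma}c_{y\sigma}
+U\sum_x(n_{x\uparrow}-\tfrac12)(n_{x\downarrow}-\tfrac12)
-h\sum_xe_x(n_{x\uparrow}-n_{x\downarrow}).
\end{align}
The graph has no boundary and its two sublattices have the same size. Let $p_X(U,T,h)=T|X|^{-1}\ln\tr e^{-H/T}$, extended by continuity to $T=0$. For any sequence $X_n$ of such graphs whose girth tends to infinity, we set
\begin{align}\label{Pdef}
P(U,T,h)=\lim_{n\to\infty}\big(p_{X_n}(U,T,h)-p_{X_n}(U,T,0)\big).
\end{align}
For small $U$, this limit exists and is independent of the sequence (Lemma \ref{limitlemma}). The staggered magnetization is $m=\partial_hP$. The spontaneous magnetization, the order parameter, and the N\'eel temperature are
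\[
m_\AF(U,T)=\lim_{h\downarrow0}\frac{P(U,T,h)}{h},\qquad
\Delta_\AF=\frac{Um_\AF}{2},\qquad
T_N(U)=\sup\{T\,|\,m_\AF(U,T)>0\}.
\]
The spin rotation symmetry is spontaneously broken when $m_\AF>0$.

\subsection{Mean-field equation}
The density of states of the Bethe lattice is supported on $[-2,2]$, where
\[
N(\epsilon)=\frac{zb\sqrt{4-\epsilon^2}}{2\pi(z^2-b\epsilon^2)},\qquad N(0)=\frac{b}{\pi z}.
\]
The Hartree--Fock equation for the order parameter, in the form used in \cite{LL}, is $1/U=I(\Delta,T)$ with
\begin{align}\label{Idef}
I(\Delta,T)=\int_0^\infty N(\epsilon)\frac{\tanh\big(\sqrt{\Delta^2+\epsilon^2}/2T\big)}{\sqrt{\Delta^2+\epsilon^2}}\,d\epsilon .
\end{align}
By Lemma \ref{Ilemma}, the corresponding critical temperature is
\begin{align}\label{THF}
T_N^\HF=\Theta e^{-\frac{1}{N(0)U}}\big(1+O(e^{-c/U})\big),\qquad
\Theta=\frac{8e^\gamma}{\pi}\exp\Big(-\frac{b-1}{\sqrt b}\arctan\frac1{\sqrt b}\Big),
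\end{align}
where $\gamma$ is Euler's constant.

\subsection{Brief description of main results}
We prove three theorems about \eqref{H}.
\begin{enumerate}[$-$]
\item Theorem \ref{Neelth} shows that there is a phase transition for every small $U>0$, and that $T_N/T_N^\HF$ tends to an explicit constant $q_z<1$.
\item Theorem \ref{ratioth} gives the limit of the gap ratio $\Delta_\AF/T_N$ at all temperatures below $T_N$, including $T=0$.
\item Theorem \ref{stateth} provides the equation which replaces the mean-field equation. It holds uniformly in the temperature and the field, and it implies the other two theorems.
\end{enumerate}

\subsection{Universality}
Let
\[
J(x,y)=\int_0^\infty\bigg(\frac{\tanh\big(\sqrt{x^2+\epsilon^2}/2y\big)}{\sqrt{x^2+\epsilon^2}}-\frac{\tanh(\epsilon/2)}{\epsilon}\bigg)d\epsilon .
\]
The function $f_\BCS$ is defined on $[0,1]$ by $J(f_\BCS(y),y)=0$. It is continuously differentiable on $[0,1)$ and satisfies $f_\BCS(0)=\pi e^{-\gamma}$, see \cite{LT,LL}. We find that fluctuations reduce both $T_N$ and $\Delta_\AF$ by a factor which depends on the lattice and does not tend to one as $U\downarrow0$. This factor cancels in the gap ratio, which converges to $f_\BCS(T/T_N)$ for every $z$.

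\subsection{Related other works}
For mathematical results on Hartree--Fock theory of the Hubbard model, see \cite{BLS,LL,LL2}. For the full model, magnetic order is known when the sublattices have different sizes \cite{L,SQT} and on complete bipartite graphs \cite{SC}. Goto and Koma \cite{GK} proved antiferromagnetic order by reflection positivity in a strongly coupled lattice fermion model with explicit antiferromagnetic interactions. Weak coupling expansions on the square lattice control the normal phase down to exponentially small temperatures \cite{R,BGM}. We know of no earlier proof of N\'eel order for the weakly coupled Hubbard model on regular graphs of fixed degree.

The model with $z=3$ was studied numerically by Lunts, Georges, Stoudenmire, and Fishman \cite{LGSF}, who found an ordered ground state and expected $m_\AF\sim e^{-c/U}$. A constant reduction of the mean-field scale was predicted by Gor'kov and Melik-Barkhudarov \cite{GM} for the Fermi gas. For the Hubbard model it was predicted by van Dongen \cite{vD} and by Mart\'in-Rodero and Flores \cite{MF}; see also \cite{GY}. These predictions rest on second-order perturbation theory, and the calculation in Section \ref{secondsubsec} is the Bethe lattice version of theirs. Our contribution is the control of all higher orders in the ordered phase.

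We use the cavity method (see e.g.\ \cite{LSS}), the tree and determinant bounds of constructive field theory \cite{SW,PS}, and the fermionic Lee--Yang theorem of Rayudu, Misawa, Zhao, and Takahashi \cite{RMZT}. The use of zero-free regions to pass to local limits of graphs is familiar from \cite{ACFK}.

\subsection{Organization of the paper}
Section \ref{mainsec} contains the theorems and Section \ref{prelimsec} some preparations. In Section \ref{recsec}, we integrate out the tree one generation at a time. Terms with four or more fields contract under this recursion. The low frequencies, whose propagator has $L^1$ norm of order $1/U$, are handled by integrating them with a delay. The quadratic terms do not contract and lead to a self-consistency equation. We estimate them in Section \ref{selfsec} and solve the equation in Section \ref{cavitysec}. The theorems are proved in Section \ref{asymsec}.

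\subsection{Notation}
Unless otherwise stated, the positive constants $C$ and $c$, and those implied by $O(\cdot)$, depend only on $z$. Spins are identified with $\sigma=\pm$, and $\jp{x}=1+|x|$. We assume $T=1/\beta>0$ until Section \ref{finalsubsec}. The frequencies $\omega,\nu$ range over $\pi T(2\mathbb Z+1)$. The kernel of a function $f(\omega)$ is $T\sum_\omega e^{-i\omega\tau}f(\omega)$, and $\|f\|_{L^1}$ is the $L^1$ norm of this kernel on $[0,\beta)$. We also write
\[
\|f\|_p^p=T\sum_\omega|f(\omega)|^p,\qquad \nabla f(\omega)=\frac{f(\omega+2\pi T)-f(\omega)}{2\pi T}.
\]

\section{Main results}\label{mainsec}

\subsection{The N\'eel temperature}
Define
\begin{align}\label{alphadef}
\alpha=\frac1\pi\int_0^1\frac{(1+r^2)(1+r^4/b^3)}{(1+r^2/b)^2(1-r^4/b^2)}\,dr,\qquad
q_z=e^{-\frac{\alpha}{N(0)}},\qquad T_*=q_z\Theta e^{-\frac1{N(0)U}}.
\end{align}
For example, $q_3\approx0.21$ and $q_6\approx0.25$, and $q_z\to e^{-4/3}$ as $z\to\infty$.

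\begin{theorem}[Existence of order and small $U$ behavior of $T_N$]\label{Neelth}
Let $z\geq3$. For all sufficiently small $U>0$,
\begin{align*}
&m_\AF(U,T)>0\qquad\text{if }\ 0\leq T\leq(1-CU^{1/5})T_*,\\
&m_\AF(U,T)=0\qquad\text{if }\ T\geq(1+CU^{1/5})T_*.
\end{align*}
In particular, $T_N/T_N^\HF=q_z+O(U^{1/5})$ as $U\downarrow0$.
\end{theorem}
\begin{proof} See Section \ref{finalsubsec}. \end{proof}

\subsection{The gap ratio}

\begin{theorem}[Universality]\label{ratioth}
Let $z\geq3$. Uniformly for $T/T_N(U)$ in any fixed compact subset of $[0,1)$,
\[
\frac{\Delta_\AF(U,T)}{T_N(U)}=f_\BCS\Big(\frac{T}{T_N(U)}\Big)+O(U^{1/5})\qquad\text{as $U\downarrow0$}.
\]
In particular, the spontaneous magnetization of the ground state is
\[
m_\AF(U,0)=\frac{2\pi e^{-\gamma}q_z\Theta}{U}\,e^{-\frac{\pi z}{(z-1)U}}\big(1+O(U^{1/5})\big).
\]
\end{theorem}
\begin{proof} See Section \ref{finalsubsec}. \end{proof}

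\subsection{The equation of state}

\begin{theorem}[Corrected mean-field equation]\label{stateth}
Let $z\geq3$ and let $U>0$ be sufficiently small. For all $T>0$ and $h\in(0,1]$, the effective field $D=h+\frac U2m(U,T,h)$ satisfies $UI(D,T)\leq C$ and
\begin{align}\label{state}
\frac{h}{UD}=\frac1U-I(D,T)+\alpha U^2I(D,T)^2+O(U^{1/5}).
\end{align}
\end{theorem}
\begin{proof} See Section \ref{statesubsec}. \end{proof}

Hartree--Fock theory keeps only the first two terms on the right-hand side of \eqref{state}. The third term is of order one in the ordered phase.

\begin{remark}\upshape
A spin rotation followed by a particle-hole transformation of the down spins maps \eqref{H} to the attractive Hubbard model in a uniform pairing field. The theorems therefore also prove superconducting order, with the BCS gap ratio, in the half-filled attractive model.
\end{remark}

\section{Preliminaries}\label{prelimsec}

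\subsection{Grassmann integrals}
The label $\xi$ of a Grassmann field consists of a discrete index, a time $\tau\in[0,\beta)$, and the choice of $\psi$ or $\bar\psi$. Fix a time-independent weight $\rho(\xi)>0$. If a functional $F$ has antisymmetric kernels $F_n$, which may be measures, we set
\[
|F|_\lambda=\sum_n\lambda^n\int|F_n(\xi_1,\dots,\xi_n)|\prod_j\rho(\xi_j)\,d\xi_j,\qquad |F|=|F|_1 .
\]
A covariance $\cC$ has \emph{determinant bound} $\delta$ if
\[
\big|\det\big((p_i\cdot p_j')\,\cC(\xi_i,\xi_j')\big)_{i,j\leq n}\big|\leq\delta^{2n}\prod_i\rho(\xi_i)\rho(\xi_i')
\]
for all $n$, all labels, and all unit vectors $p_i,p_j'$. We use two facts from \cite{PS}. First, determinant bounds add when covariances are added. Second, a Gram matrix of vectors of length at most $\delta\rho$ has determinant bound $\delta$, also after multiplication by the indicator of $\tau>\tau'$, $\tau<\tau'$, or $\tau=\tau'$. Hence, for $\rho=1$, the kernel of $f(\omega)$ has determinant bound $C\|f\|_1^{1/2}$. The kernel of $1/(i\omega+1)$ has determinant bound $C$, because $e^{-|\tau-\tau'|}$ is a Gram matrix. Both statements remain true if the value at equal times is replaced by zero.

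Let $\E$ denote Gaussian integration of some of the fields, with covariance $\cC$. For even $W$, put
\[
\cR W=\ln\E e^W,\qquad \langle F\rangle_W=\frac{\E(Fe^W)}{\E e^W},\qquad
\langle F;F'\rangle_W=\langle FF'\rangle_W-\langle F\rangle_W\langle F'\rangle_W .
\]
For the remaining fields, we have $\partial_\xi\cR W=\langle\partial_\xi W\rangle_W$.

\begin{lemma}\label{treelemma}
Let $1\leq\lambda<\lambda'$, suppose that $\cC$ has determinant bound $1$, and set
\[
\tn{W}=\sup_\xi\rho(\xi)^{-1}\int|\cC(\xi,\xi')|\,|\partial_{\xi'}W|_{\lambda'}\,d\xi'.
\]
Then $|\E F|_\lambda\leq|F|_\lambda$. If $\tn W\leq c$, then the expansions in powers of $W$ converge and
\[
|\langle F\rangle_W-\E F|_\lambda\leq C\tn W|F|_{\lambda'},\qquad
|\langle F;F'\rangle_W|_\lambda\leq C\tn{F'}|F|_{\lambda'},
\]
where $c$ and $C$ depend only on $\lambda'-\lambda$.
\end{lemma}
\begin{proof}
The first claim is the determinant bound. The fermionic tree formula \cite{SW} writes the truncated expectation of $F,W_1,\dots,W_n$ as a sum over trees on $n+1$ vertices. Each edge carries a covariance, and the other integrated fields give an average of determinants of the above form. Root the tree at $F$ and integrate from the leaves inwards. The vertex $i$ gives a factor $\tn{W_i}$. A vertex with $d$ children gives in addition a factor $d!(\lambda'-\lambda)^{-d}$ from its $d$ derivatives. Since $\sum_{\text{trees}}\prod d_i!\leq4^nn!$, the truncated expectation is bounded by $n!C^n|F|_{\lambda'}\prod_i\tn{W_i}$. Summing over $n$ proves the lemma.
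\end{proof}

We will twice use the Earle--Hamilton theorem \cite{EH}: a holomorphic map of an open ball in a complex Banach space into the concentric ball of half the radius has a unique fixed point. This point is the limit of the iterates, so it depends holomorphically on parameters.

\subsection{The thermodynamic limit}
Let $\T$ be the infinite $z$-regular tree and let $\Delta_1=4zt+4$. After the gauge transformation $c_{x\sigma}\to e_xc_{x\sigma}$, the free propagator is $(i\omega+\sigma e h-t\mathsf A)^{-1}$.

\begin{lemma}\label{limitlemma}
There is a $U_0>0$ such that the following holds for all $T$.
\begin{enumerate}[$(a)$]
\item For complex $|U|<U_0$ and $|h-\Delta_1|<2$, the magnetization $\partial_hp_{X_n}$ converges to the sum $m(U,T,h)$ of its perturbation series on $\T$.
\item For $0\leq U<U_0$, the convergence extends to $\re h>0$, and $m$ is analytic there. The limit \eqref{Pdef} exists, also for $T=0$.
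\end{enumerate}
\end{lemma}
\begin{proof}
$(a)$ We have $\|(i\omega\pm h)^{-1}\|_{L^1}\leq1/\re h$. The Neumann series in $t\mathsf A$ therefore shows that the propagator is absolutely integrable over space and time, with exponential decay in space, uniformly in $X$ and $T$. It differs from $1/(i\omega+1)$ by $O(\jp\omega^{-2})$ in operator norm, so it has determinant bound $C$. By Lemma \ref{treelemma}, the series converges uniformly in $X$. Each coefficient is an absolutely convergent sum over connected graphs, and it tends to its value on $\T$ as the girth grows.

$(b)$ By \cite{RMZT}, $\tr e^{-H/T}\neq0$ for $U\geq0$ and $\re h>0$. We recall the argument. With $S_{x\sigma}=\sigma e_x(n_{x\sigma}-\frac12)$, the last two terms of \eqref{H} are $-U\sum S_{x\uparrow}S_{x\downarrow}-h\sum S_{x\sigma}$. Take a Trotter approximation with step $\varepsilon$ and an independent field in the right half-plane for each site, spin, and time. For $U=0$, the trace is a nonzero multiple of $\prod_\sigma\det(1+\prod_je^{\varepsilon t\mathsf A}e^{\varepsilon\sigma eh_{\sigma j}})$. The factor $e^{\varepsilon t\mathsf A}$ preserves the form $\sigma\sum_xe_x|f_x|^2$ and the factor $e^{\varepsilon\sigma eh_{\sigma j}}$ strictly increases it, so the determinant is nonzero. The interaction adds ferromagnetic pair couplings, which preserve this property \cite{LS}. Hurwitz's theorem removes the approximation.

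The functions $p_{X_n}$ are thus analytic for $\re h>0$, with real parts locally bounded above, and they form a normal family. Vitali's theorem extends the convergence in $(a)$. Since $|\partial_hp_X|\leq1$ for real $h$, the limit \eqref{Pdef} exists. The case $T=0$ follows from $|p_X(U,T,h)-p_X(U,0,h)|\leq T\ln4$.
\end{proof}

\subsection{Propagators on the tree}
Fix an end of $\T$, so that each site has one parent and $b$ children. We write $x\leq y$ if $x$ is $y$ or a descendant of $y$, and $\T_y=\{x\leq y\}$. The graph distance is $d(x,y)$. Given two functions $g_\pm(\omega)$ and a spin $\sigma$, define for $x,x'\leq y$
\begin{align}\label{Cydef}
u(x,y)=\prod_{x\leq w<y}tg_{\sigma e_w},\qquad
\cC_y[g](x,x')=u(x,y)\,g_{\sigma e_y}\,u(x',y),
\end{align}
and let $\mathcal G[g]=\sum_y\cC_y[g]$. If $\mathsf P$ evaluates a function at the parent, then $\mathsf A=\mathsf P+\mathsf P^*$ and $\mathcal G[g]=(1-tg\mathsf P)^{-1}g(1-t\mathsf P^*g)^{-1}$. Since $bt^2=1$, it follows that
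\begin{align}\label{Ginverse}
\mathcal G[g]^{-1}=g_{\sigma e}^{-1}+g_{-\sigma e}-t\mathsf A,\qquad
\mathcal G[g](x,x)=\frac{g_{\sigma e_x}}{1-g_+g_-/b}.
\end{align}
We always impose the particle-hole symmetry
\begin{align}\label{phsym}
g_-(\omega)=-g_+(-\omega).
\end{align}
The expectation of $n_{x\sigma}-\frac12$ with respect to $\mathcal G[g]$ is then $\frac12\sigma e_xm^0[g]$, where
\begin{align}\label{m0def}
m^0[g]=T\sum_\omega\frac{g_+-g_-}{1-g_+g_-/b}.
\end{align}
The free propagator in a staggered field $\Delta$ is $\mathcal G[g^0]$ with
\begin{align}\label{g0def}
g^0_\pm=\frac{-i\omega\pm\Delta}{E}\,r(E),\qquad E=\sqrt{\omega^2+\Delta^2},\qquad r(E)=\frac{\sqrt{E^2+4}-E}{2}.
\end{align}
The spectral theorem for $t\mathsf A$ gives $m^0[g^0]=2\Delta I(\Delta,T)$.

\section{The cavity recursion}\label{recsec}
In Sections \ref{recsec}--\ref{cavitysec}, $U$ is complex and $L$ is a sufficiently large parameter. Eventually, $L$ will be of order $1/U$. We set
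\[
s=b^{1/400},\qquad k=\lfloor\log_bL\rfloor .
\]

\subsection{Definition of the recursion}
The fields carry a species $i\in\{\uparrow,\downarrow,0\}$ and a copy index in $\{1,\dots,K\}$. The species $0$ will have zero covariance and serves as a source for the magnetization. The Hubbard model corresponds to $K=1$; other values are used only in the proof of Lemma \ref{keylemma}. With $n_i=\bar\psi_i\psi_i$, the interaction at $x$ is
\[
\mathcal U_x(\psi)=-U\sum_{\text{copies}}\int_0^\beta\big(n_\uparrow n_\downarrow-e_xn_0(n_\uparrow-n_\downarrow)\big)d\tau .
\]
For each site $y$, let $\cC_y^<$ and $\cC_y^>$ be time translation invariant covariances for fields on $\T_y$. They will contain the low and high frequencies. \emph{We set both equal to zero at equal times}, which amounts to Wick ordering the interaction. We call the covariances \emph{admissible} if the following hold with a fixed constant $A$.
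\begin{enumerate}
\item[(A1)] For $x,x'\leq y$, the $L^1$ norms in time, summed over either one of the two internal indices, are at most $AL(ts)^{d(x,y)+d(x',y)}$ for $\cC_y^<$, and at most $A(\ln L)(ts)^{d(x,y)+d(x',y)}$ for $\cC_y^>$.
\item[(A2)] With the weight $(ts^2)^{d(x,y)}$, the covariances $\cC_y^<$ and $\cC_y^>$ have determinant bounds $AL^{-1/2}$ and $A$, respectively.
\end{enumerate}
The constants in this section may depend on $A$ but not on $K$.

For $x\leq o$, write $|x|=d(x,o)$. To each site $o$ we attach an even functional $V_o$ of \emph{outer} fields $\psi_x$, $x\leq o$, and of \emph{pending} fields $\phi_{x,y}$, where $x\leq y\leq o$ and $|y|<k$. Additive constants are ignored. The step at $o$ has three parts.
\begin{enumerate}[$(i)$]
\item Add $\mathcal U_o(\psi_o)$ to the sum of the functionals of the children of $o$, and substitute $\psi_x\to\psi_x+\phi_{x,o}+\zeta_x$. Call the result $W_o$.
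\item For each $y$ with $|y|=k$, integrate the fields $\phi_{\cdot,y}$ with covariance $\cC^<_y$. Then integrate $\zeta$ with covariance $\cC^>_o$.
\item Write $\cR^>\cR^<W_o=Q_o+V_o$, where $Q_o$ consists of the terms with two outer fields and no other field.
\end{enumerate}
Thus the low frequencies belonging to a site are integrated $k$ generations later than its high frequencies.

Let $\hat Q_o^i(x,x';\omega)$ be the Fourier transform of the coefficient of $\bar\psi_{x,i}\psi_{x',i}$ in $Q_o$, summed over both copy indices and divided by $K$. For fixed $\omega$, set
\[
[\hat Q]=\sup_{o,i}\sum_{x,x'\leq o}(ts^2)^{|x|+|x'|}|\hat Q^i_o(x,x';\omega)|.
\]

\subsection{Convergence}

\begin{lemma}\label{reclemma}
For admissible covariances and $|U|\leq L^{-3/5}$, the recursion has a solution which is holomorphic in $U$ and in the covariances. It satisfies $[\hat Q]\leq C$, and $\hat Q$ vanishes to second order at $U=0$.
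\end{lemma}
\begin{proof}
Give $\psi_x$ the weight $R(ts^2)^{|x|}$, and give $\phi_{x,y}$ and $\zeta_x$ the weight $R^{1/2}(ts^2)^{|x|}$. Choose $R\geq A^2$ so large that $R+2R^{1/2}\leq s^{1/2}R$. Since $(ts^2)^k\geq L^{-1/2}$, both integrations in $(ii)$ have determinant bound $1$. We work in the Banach space of families $V=(V_o)$ without terms of the type $Q_o$, with the norm
\[
\|V\|=\sup_o\sup_\xi\,(s^3/t)^{|x(\xi)|}\,|\partial_\xi V_o|,
\]
where $x(\xi)$ is the site $x$ of the field $\xi$. For $W$ and $\cR^<W$ we use the same norm with $|\cdot|_\lambda$ in place of $|\cdot|$, where $\lambda=s^{1/2}$ and $\lambda=s^{1/4}$, respectively. Let $W^{\rm old}$ be the sum of the terms of $W$ that contain a field $\phi_{x,y}$ with $|y|=k$. Since $\sum_x(ts)^{|x|}(t/s^3)^{|x|}=\sum_ns^{-2n}$, condition (A1) gives
\begin{align}\label{treecost}
\tn{W}_<\leq CL\|W^{\rm old}\|,\qquad \tn{\cR^<W}_>\leq C(\ln L)\|\cR^<W\|.
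\end{align}

Let $\cL$ be the step with $\mathcal U$ omitted and $\cR$ replaced by $\E$. Passing from a child to its parent and making the substitution multiplies the norm of a term of degree $n$ by at most
\begin{align}\label{powercount}
(s^3/t)(ts^3)^{n-1}=t^{n-2}s^{3n}.
\end{align}
This equals $s^6$ for $n=2$ and is at most $\theta=s^{12}/b<1$ for $n\geq4$. Gaussian integration increases neither the norm nor the degree. Moreover, $\cL^k$ annihilates the quadratic terms, because each of them contains a pending field. Hence
\begin{align}\label{Lsum}
\sum_{j\geq0}\|\cL^j\|\leq Cs^{6k}\leq CL^{1/50}.
\end{align}

The first-order term $V^{(1)}$ is the sum of the iterates of $\mathcal U$ under $\cL$. It is purely quartic because of the Wick ordering, so $\|V^{(1)}\|\leq C|U|$. Only interactions at depth $k$ or more contribute to the old part of the corresponding $W^{(1)}$. This part therefore has norm at most $C|U|\theta^k\leq L^{-11/10}$. This gain is the purpose of the delay.

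With $V=V^{(1)}+V'$, the recursion becomes $V'=(1-\cL)^{-1}\mathcal N$, where $\mathcal N$ is obtained from
\[
(\cR^>-\E^>)\cR^<W+\E^>(\cR^<-\E^<)W^{\rm old}
\]
by dropping the terms of the type $Q_o$. Suppose that $\|V'\|<L^{-11/10}$. Then $\|W\|\leq CL^{-3/5}$ and $\|W^{\rm old}\|\leq CL^{-11/10}$. By Lemma \ref{treelemma} with $F=\partial_\xi W^{\rm old}$ and $F=\partial_\xi\cR^<W$, both quantities in \eqref{treecost} are $O(L^{-1/10})$ and
\[
\|\mathcal N\|\leq C(\ln L)L^{-6/5}+CL\cdot L^{-11/5}.
\]
In view of \eqref{Lsum}, $\|(1-\cL)^{-1}\mathcal N\|\leq\frac12L^{-11/10}$, so the Earle--Hamilton theorem applies. Finally, $[\hat Q]\leq C\|Q\|\leq C$, because $\sum_x(ts^2)^{|x|}(t/s^3)^{|x|}<\infty$.
\end{proof}

\subsection{Dependence on a single frequency}
The next lemma shows that changing the covariances at one frequency has an effect of order $T$ at other frequencies. For a set $S$ of copies, let $1_S$ be the projection onto the vectors supported in $S$, and let $\Pi_S$ be the orthogonal projection onto the indicator vector of $S$.

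\begin{lemma}\label{varlemma}
In Lemma \ref{reclemma}, vary the covariances in a direction $\dot\cC$ which is supported at one frequency $\nu$ and has absolute row and column sums at most $(ts)^{d(x,y)+d(x',y)}$ in the internal indices. Suppose that either
\begin{enumerate}[$(a)$]
\item $\nu\neq\omega$, or
\item $\dot\cC$ acts on the copies as $1_S-\Pi_S$, and the covariances are invariant under permutations of $S$.
\end{enumerate}
Then the derivative of $\hat Q(\omega)$ satisfies $[\dot{\hat Q}]\leq CTL^3$.
\end{lemma}
\begin{proof}
Let $\mathcal X^\nu$ be the space of functionals whose kernels have total frequency $\nu$, with the norm $T|F|$, and let $\mathcal X^0$ be the time translation invariant ones. A variation of $W$ by $F$ changes $\cR W$ by $\langle F\rangle_W$. A variation of the covariance acts in the same way, with
\[
F=\int\dot\cC(\xi,\xi')\big(\pm\partial_\xi\partial_{\xi'}W\pm\partial_\xi W\,\partial_{\xi'}W\big)d\xi\,d\xi'.
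\]
The time dependence of $\dot\cC$ is $Te^{-i\nu(\tau-\tau')}$. Since $b^k\leq L$ and $T|W|\leq CK\|W\|$, the first term has norm at most $CTKL$ in $\mathcal X^0$. The second term is a sum of products $BB'$ of odd functionals. We regard it as an element of the projective tensor product $\mathcal X^\nu\hat\otimes\mathcal X^{-\nu}$, where it has norm at most $CTK$.

Accordingly, we represent $\dot V_o$ by a pair $(Z_o,\mathsf B_o)$ in $\mathcal X^0\oplus(\mathcal X^\nu\hat\otimes\mathcal X^{-\nu})$. We propagate it by means of
\[
\langle Z+BB'\rangle_W=\big(\langle Z\rangle_W+\langle B;B'\rangle_W\big)+\langle B\rangle_W\langle B'\rangle_W,
\]
keeping the last term in the tensor product. The quantity $|\partial_\xi B'|$ is independent of time, and the $L^1$ norm in time of $\cC(\xi,\xi')/\rho(\xi)\rho(\xi')$ is at most $CLb^k$. Hence $\tn{B'}$ is at most $CL^2$ times the norm of $B'$. By Lemma \ref{treelemma} and the bound $O(L^{-1/10})$ on \eqref{treecost}, the linearized step has the form
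\[
\mathsf B\mapsto\cL\mathsf B+O(L^{-1/10})\mathsf B,\qquad
Z\mapsto\cL Z+O(L^{-1/10})Z+O(L^2)\mathsf B .
\]
On tensors, $\cL$ acts on each factor separately and then drops the products of two single outer fields. The sum over the $b$ children gives a factor $b(ts^3)^n$ in total degree $n$, which equals \eqref{powercount}. Terms of total degree two again disappear after $k$ steps. So \eqref{Lsum} holds in both spaces, and the Neumann series gives
\[
\|\mathsf B\|\leq CTKL^{1/50},\qquad \|Z\|\leq CTKL^{2+1/25}.
\]

The contribution of the first component to $[\dot{\hat Q}]$ is therefore at most $CTL^3$. The contribution of the second consists of products of two single fields of frequency $\nu$, so it vanishes in case $(a)$. In case $(b)$, it is a sum of terms $\sum_{j,j'\in S}(1_S-\Pi_S)_{jj'}B_jB'_{j'}$, where $B_j$ and $B'_{j'}$ are linear and depend equivariantly on $j$ and $j'$. After the sum over the external copy indices, their coefficients are independent of $j$ and $j'$. Hence these terms vanish as well.
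\end{proof}

\section{Estimates for the self-energy}\label{selfsec}

\subsection{Backgrounds}
Fix a smooth even function $\chi_0$ with values in $[0,1]$ which equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$, and let $\chi(\omega)=\chi_0(L\omega)$. Suppose that $g$ satisfies \eqref{phsym} and
\begin{align}\label{gcond}
|g_\pm|\leq s^{1/2},\qquad \Big|g_\pm-\frac1{i\omega+1}\Big|\leq\frac{C}{\jp\omega^2},\qquad
|\nabla g_\pm|\leq\frac{C}{\jp\omega(|\omega|+e^{-L})}.
\end{align}
A \emph{background} $\cC$ is a family $\cC_y^<=\chi\,\cC_y[g]$, $\cC_y^>=(1-\chi)\cC_y[g]$, or a translate of such a family by $\pm2\pi T$ in frequency. The distance between two backgrounds is
\[
\|\cC-\cC'\|_1=T\sum_\nu\sup\,(ts)^{-d(x,y)-d(x',y)}\big|(\cC-\cC')^{\lessgtr}_y(x,x';\nu)\big|,
\]
where the supremum is over the sites, the spin, and the two types.

\begin{lemma}
Backgrounds are admissible.
\end{lemma}
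\begin{proof}
A translation multiplies the kernels by phases and can be ignored. The entry $\cC_y[g](x,x')$ depends on $x,x'$ only through the two distances to $y$. If their sum is $n$, it is $t^n$ times a product of $n+1$ factors $g_\pm$. We apply the determinant bounds of Section \ref{prelimsec} to each pair of distances and sum. This gives (A2), because $\|\chi\|_1\leq C/L$ and because the entries are $O((ts)^n\jp\omega^{-2})$ once $1/(i\omega+1)$ is subtracted for $n=0$.

For (A1), divide an entry by $(ts)^n$ and split it into smooth dyadic pieces with $|\omega|\asymp a$, the lowest piece covering $|\omega|\leq e^{-L}$. The Cauchy--Schwarz inequality and \eqref{gcond} give, for each piece $f$,
\[
\|f\|_{L^1}\leq C\big(a^{-1/2}\|f\|_2+a^{1/2}\|\nabla f\|_2\big)\leq C\min(1,a^{-1}).
\]
The sum over the pieces is $O(L)$ for $\cC^<$ and $O(\ln L)$ for $\cC^>$.
\end{proof}

\subsection{Bridges and blocks}
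For $K=1$, the Taylor expansion of $\hat Q_o$ in $U$ is a sum over connected Feynman graphs with two external legs. The vertices lie in $\T_o$. Each line joins two distinct vertices and has a type $\lessgtr$ and a label $y\leq o$, which is a common ancestor of its endpoints. A graph occurs if all its lines have been integrated by the step at $o$ and no part of it was removed, as a term of $Q_{o'}$, at an earlier step.

A line is a \emph{bridge} if its removal disconnects the graph. All vertices have even degree, so a bridge separates the two external legs and carries their spin and frequency. Deleting the bridges leaves a chain of \emph{blocks}.

We now let the bridges vary independently of the blocks. Let $v=(v_+,v_-)$ and $\vartheta$ be complex numbers with $|v_\pm|\leq s$ and $|\vartheta|\leq2$, and let $\cC,\cC'$ be backgrounds. Define $\hat Q(\omega;v,\vartheta;\cC,\cC')$ by the same sum over graphs, with two changes:
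\begin{enumerate}[$-$]
\item the bridges have the values $\mathcal V_y^<=\vartheta\,\cC_y[v]$ and $\mathcal V_y^>=(1-\vartheta)\cC_y[v]$;
\item each block is given the average of its values in the backgrounds $\cC$ and $\cC'$.
\end{enumerate}
The original $\hat Q$ is recovered for $\cC'=\cC$, $v=g(\omega)$, and $\vartheta=\chi(\omega)$.

\begin{lemma}\label{keylemma}
Let $\eta=L^{-6/5}$. For $|U|\leq L^{-2/3}$, this power series in $U$ converges, and
\[
[\hat Q(\cC,\cC')]\leq C\eta,\qquad
[\hat Q(\cC,\cC')-\hat Q(\cC,\cC)]\leq C\eta\|\cC-\cC'\|_1 .
\]
\end{lemma}
\begin{proof}
We will show that the coefficient of $U^n$ satisfies both estimates with $C\eta$ replaced by either of
\begin{align}\label{twobounds}
C_nL^{n/25}\qquad\text{and}\qquad CL^{3+3n/5}.
\end{align}
The lemma follows by using the first bound for $2\leq n\leq70$ and the second for $n>70$.

\emph{The first bound.} Factor out $(ts)^{d(x,y)+d(x',y)}$ from each line. The rest of a line in a block is the sum of two parts. One has a kernel bounded in $L^1$ and $L^\infty$, and the other is bounded in $\|\cdot\|_1$ and in the supremum norm over frequencies. A connected graph with such lines is bounded by $C_n$ at any external frequencies. Indeed, each cluster formed by lines of the first kind is bounded by using the $L^1$ norm on a spanning tree and the $L^\infty$ norm on its other lines. For the lines of the second kind, we use the supremum norm on a tree that spans the clusters and $\|\cdot\|_1$ on the others. For the difference, we change the lines one at a time. The changed line is not a bridge, so we may fix its frequency, bound the remaining connected graph, and sum. This yields the factor $\|\cC-\cC'\|_1$.

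It remains to sum over positions and labels. Draw each half-line as the path from its vertex up to its label, or up to $o$ for an external leg. Each traversal of an edge of $\T$ has weight at most $ts^2$. Every edge of the subtree spanned by $o$ and the vertices is traversed a positive even number of times. The vertices, labels, and branch points divide this subtree into at most $4n$ segments, and the number of traversals is constant on each segment. A segment of length $l$ can be embedded in at most $b^l$ ways. If it is traversed four or more times, the sum over $l$ is bounded by $C$.

If it is traversed twice, then $l\leq k$. Otherwise, let $o'$ be the $k$th ancestor of its lower end. All lines with labels in $\T_{o'}$ would be integrated by the step at $o'$, and the part of the graph in $\T_{o'}$ would be removed as a term of $Q_{o'}$. Such a segment therefore contributes at most $\sum_{l\leq k}s^{4l}\leq CL^{1/100}$. This proves the first bound.

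\emph{The second bound.} Take $K$ even, split the copies into halves $S$ and $S'$, and let $\Pi=\Pi_{S\cup S'}$. Consider the covariances
\[
\begin{cases}
\cC\otimes1_S+\cC'\otimes1_{S'} & \text{at frequencies }\nu\neq\omega,\\
\cC\otimes(1_S-\Pi_S)+\cC'\otimes(1_{S'}-\Pi_{S'})+\mathcal V\otimes\Pi & \text{at the frequency }\omega.
\end{cases}
\]
The three terms with rank one projections have bounded $L^1$ norms and determinant bounds $C(T/K)^{1/2}$. Thus these covariances are admissible for all large $K$. The same is true with $\cC+\lambda(\cC'-\cC)$, $|\lambda|\leq2$, in place of $\cC'$. Lemma \ref{reclemma} gives $[\hat Q]\leq C$. Lemma \ref{varlemma}, summed over $\nu$, bounds the $\lambda$-derivative by $CL^3\|\cC-\cC'\|_1$. Cauchy's estimate in $U$ now gives the second bound in \eqref{twobounds} for the model with $K$ copies.

Let $K\to\infty$ at fixed order. The sum over graphs converges absolutely, by the first part. The rank one projections have entries $O(1/K)$. If they are used on $p$ lines whose removal leaves $p'$ components, the normalized sum over copies is $O(K^{p'-p-1})$. This tends to zero unless all $p$ lines are bridges. In the limit, each block therefore lies in one copy, and its value depends only on whether that copy is in $S$ or $S'$. On the bridges, $1_S-\Pi_S$ and $1_{S'}-\Pi_{S'}$ give zero, and $\Pi$ averages each block over the two halves. The limit is thus $\hat Q(\omega;v,\vartheta;\cC,\cC')$.
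\end{proof}

\subsection{The self-energy}
Fix a site $y$ with $e_y=1$, form $u$ from $v$ as in \eqref{Cydef}, and define
\begin{align}\label{kappadef}
\kappa_\sigma=\sum_{o\text{ child of }y}\ \sum_{x,x'\leq o}u(x,y)\hat Q_o^\sigma(x,x')u(x',y),\qquad
\mu=\sum_{o\geq y}\hat Q_o^0(y,y).
\end{align}
Both are bounded by $C[\hat Q]$. For $\mu$ this holds because $\hat Q^0_o(x,x)$ is the same at all $b^{|x|}$ sites of a given depth. On the other sublattice, $\kappa_+$ and $\kappa_-$ are interchanged and $\mu$ is unchanged. When $\cC=\cC'$ is the background of $g$, we write $\kappa_\sigma(\omega;v,\vartheta;g)$ and $\mu[g]$.

\begin{lemma}\label{kappalemma}
Let $|U|\leq L^{-2/3}$, and let $\bar g_\pm=\frac12(g_++g_-)$. At fixed $v$ and $\vartheta$,
\begin{enumerate}[$(a)$]
\item $|\kappa_\sigma|\leq C\eta$ and $|\nabla\kappa_\sigma|\leq C\eta L$,
\item $|\kappa_\sigma(g)-\kappa_\sigma(\bar g)|+|\mu[g]|\leq C\eta\|g_+-g_-\|_1$,
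\item $|v_+\kappa_+-v_-\kappa_-|\leq C\eta\big(L|\omega|+\|g_+-g_-\|_1\big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By conservation of particle number, shifting $\omega$ by $2\pi T$ has the same effect on a block as translating the background. By \eqref{gcond}, the translation moves the background a distance $O(TL)$. Thus $(a)$ follows from Lemma \ref{keylemma} and the symmetry of $\hat Q$ in $\cC$ and $\cC'$. The backgrounds of $g$ and $\bar g$ are at distance $O(\|g_+-g_-\|_1)$, and $\mu[\bar g]=0$ by spin reversal. This gives $(b)$.

For $(c)$, let $\cC$ be the background of $\bar g$ and let $\cC'=\cC(\cdot-2\pi T)$. In view of $(a)$, $(b)$, and Lemma \ref{keylemma}, it is enough to show that $v_+\kappa_+=v_-\kappa_-$ at $\omega=\pi T$ for the pair $(\cC,\cC')$. By \eqref{phsym}, $\bar g$ is odd. Reversing all frequencies therefore multiplies a line from $x$ to $x'$ by $-e_xe_{x'}$. A block has an odd number of lines. If it is entered at $x$ and left at $x'$, its value in $\cC$ thus satisfies $B(-\omega)=-e_xe_{x'}B(\omega)$. Its average over the two backgrounds is $\frac12(B(\pi T)+B(-\pi T))$, which vanishes unless $e_x=-e_{x'}$.

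Now follow the path from $y$ along one external leg, through the bridges, and back along the other leg. In a nonvanishing graph, the sites visited alternate between the sublattices, also across the blocks. The graph therefore contributes a multiple of a power of $v_+v_-$ to $v_\sigma\kappa_\sigma$. By spin reversal, the contribution is the same for $\sigma=\pm$.
\end{proof}

\section{The cavity equation}\label{cavitysec}
The terms $Q_o$ were removed in the recursion, and they have to be restored by the choice of $g$. This leads to the equation
\begin{align}\label{cavity}
\frac1{g_\sigma(\omega)}+g_{-\sigma}(\omega)=i\omega+\sigma\Delta+\kappa_\sigma\big(\omega;g(\omega),\chi(\omega);g\big),\qquad\sigma=\pm .
\end{align}
At $\omega=\Delta=U=0$, it determines only the product $g_+g_-$. Lemma \ref{kappalemma} $(c)$ says that the interaction respects this degeneracy.

\subsection{Existence of a solution}
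Let $\mathcal J=\{\Delta\in(0,\Delta_1]\,|\,\Delta+T\geq e^{-L}\}$.

\begin{lemma}\label{cavitylemma}
For $|U|\leq L^{-2/3}$ and $\Delta\in\mathcal J$, equation \eqref{cavity} has a solution $g$ which satisfies \eqref{phsym} and \eqref{gcond}. It is analytic in $(U,\Delta)$, and $g-g^0$ vanishes to second order at $U=0$. Moreover,
\begin{align}\label{mbounds}
|m^0[g]-m^0[g^0]|\leq C\min(1,L^{4/5}\Delta),\qquad |\mu[g]|\leq CL^{-1/5}\Delta .
\end{align}
\end{lemma}
\begin{proof}
Fix $\Delta_0\in\mathcal J$ and a small constant $\delta>0$. Let $\Delta$ be complex with $|\Delta-\Delta_0|<\delta\Delta_0$, and write $\Omega=|\omega|+\Delta_0$. Note that $|\omega|+e^{-L}\leq2\Omega$.

We first fix $\omega$. Let $a_\pm$ be within distance $4\delta\Omega$ of $i\omega\pm\Delta_0$, and let $\varphi_\pm$ be holomorphic functions on the bidisc $|v_\pm|<s$ for which
\[
\|\varphi\|_\Omega=\sup_v\big(|\varphi_+|+|\varphi_-|+|v_+\varphi_+-v_-\varphi_-|/\Omega\big)
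\]
is small. The system $v_\sigma^{-1}+v_{-\sigma}=a_\sigma+\varphi_\sigma(v)$ is equivalent to
\[
1+v_+v_--\frac{a_+v_++a_-v_-}{2}=\frac{v_+\varphi_++v_-\varphi_-}{2},\qquad
\frac{a_+v_+-a_-v_-}{\Omega}=-\frac{v_+\varphi_+-v_-\varphi_-}{\Omega}.
\]
For bounded $\Omega$, the left-hand sides are polynomials with bounded coefficients. At the free solution \eqref{g0def} for $\Delta_0$, their Jacobian determinant is $-E\sqrt{E^2+4}/\Omega$, which has modulus at least $\sqrt2$. So the implicit function theorem applies uniformly. For large $\Omega$, we can instead iterate $v_\sigma=1/(a_\sigma+\varphi_\sigma-v_{-\sigma})$. In both cases we get a locally unique solution $v(a,\varphi)$ which is holomorphic in $(a,\varphi)$. The difference $Y(a,\varphi)=v(a,\varphi)-v(a,0)$ satisfies
\begin{align}\label{Y1}
|Y(a,\varphi)|\leq C\jp\omega^{-2}\|\varphi\|_\Omega .
\end{align}
If $a$ and $a'$ are within distance $3\delta\Omega$ of the center, Cauchy's estimates give
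\begin{align}\label{Y2}
|Y(a,\varphi)-Y(a',\varphi')|\leq C\jp\omega^{-2}\big(\|\varphi\|_\Omega|a-a'|/\Omega+\|\varphi-\varphi'\|_\Omega\big).
\end{align}

Next consider pairs $f=(f_+,f_-)$ satisfying \eqref{phsym}, and let $\|f\|$ be the least number such that
\begin{align}\label{fnorm}
|f_\pm|\leq\frac{\|f\|}{\jp\omega^2},\qquad
|\nabla f_\pm|\leq\frac{\|f\|}{\jp\omega(|\omega|+e^{-L})},\qquad
|f_+-f_-|\leq\frac{\|f\|\Delta_0}{\jp\omega\Omega}.
\end{align}
The function $g^0$ satisfies the last two bounds with a constant. If $\|f\|<\delta$, it follows that $g=g^0+f$ satisfies \eqref{gcond} and $\|g_+-g_-\|_1\leq CL\Delta_0$. Put
\[
\varphi^\omega=\kappa(\omega;\cdot,\chi(\omega);g),\qquad
\tilde f(\omega)=Y\big((i\omega+\Delta,i\omega-\Delta),\varphi^\omega\big).
\]
Reversing all spins and frequencies in the graphs gives $\kappa_-(\omega;v_+,v_-)=-\kappa_+(-\omega;-v_-,-v_+)$, so $\tilde f$ satisfies \eqref{phsym}. We claim that $\|\tilde f\|\leq C\eta L=CL^{-1/5}$.

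By Lemma \ref{kappalemma} $(a)$ and $(c)$, $\|\kappa(\omega;\cdot,\vartheta;g)\|_\Omega\leq C\eta L$ for $|\vartheta|\leq2$. Together with \eqref{Y1}, this gives the first bound in \eqref{fnorm}. It also gives the second if $2\pi T\geq\delta\Omega$, and the third if $\Delta_0\geq\delta\Omega$. In the other cases we use \eqref{Y2}. For the second bound, Lemma \ref{kappalemma} $(a)$ and Cauchy's estimate in $\vartheta$ show that
\[
\|\varphi^{\omega+2\pi T}-\varphi^\omega\|_\Omega\leq C\eta LT\jp\omega/(|\omega|+e^{-L}).
\]
For the third bound, compare with $a'=(i\omega,i\omega)$ and $\varphi'=\kappa(\omega;\cdot,\chi(\omega);\bar g)$. For these data, $Y_+=Y_-$ by spin reversal and uniqueness. By Lemma \ref{kappalemma} $(b)$, $\|\varphi^\omega-\varphi'\|_\Omega\leq C\eta L\Delta_0\jp\omega/\Omega$. This proves the claim.

The map $f\mapsto\tilde f$ is bounded and holomorphic in each coordinate, hence holomorphic. The Earle--Hamilton theorem gives a unique fixed point, and $\|f\|\leq CL^{-1/5}$. By uniqueness, the solutions for nearby $\Delta_0$ agree. The bounds \eqref{mbounds} follow from \eqref{m0def}, \eqref{fnorm}, and Lemma \ref{kappalemma} $(b)$.
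\end{proof}

\subsection{Relation to the Hubbard model}
With $g$ as in Lemma \ref{cavitylemma}, define
\begin{align}\label{hMdef}
h(U,\Delta)=\Delta-\tfrac12Um^0[g],\qquad M(U,\Delta)=m^0[g]+\mu[g]/U .
\end{align}
For real $U$ and $\Delta$, uniqueness gives $g_\sigma(-\omega)=\overline{g_\sigma(\omega)}$, so $h$ and $M$ are real.

\begin{lemma}\label{identlemma}
The identity
\begin{align}\label{ident}
m\big(U,T,h(U,\Delta)\big)=M(U,\Delta)
\end{align}
holds for $|U|\leq L^{-2/3}$ if $\Delta$ is close to $\Delta_1$. For $0<U\leq L^{-2/3}$, it holds on every interval $(\Delta',\Delta_1]\subset\mathcal J$ on which $h(U,\cdot)>0$.
\end{lemma}
\begin{proof}
Let $\Delta$ be close to $\Delta_1$. By \eqref{mbounds}, $|h(U,\Delta)-\Delta_1|<2$. By Lemma \ref{limitlemma} $(a)$, both sides of \eqref{ident} are analytic in $U$, so it is enough to compare them as power series. Iterating the free equation gives $\|g^0_\pm\|_{L^1}\leq2/\Delta_1<1/(2bt)$. Hence all sums over positions and labels below converge absolutely at each order in $U$ and may be rearranged.

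Wick order the Hubbard interaction with respect to $\mathcal G[g]$. This changes the field from $h$ to $h+\frac12Um^0[g]=\Delta$. By \eqref{Ginverse} and \eqref{cavity}, the quadratic part of the action becomes
\[
i\omega+\sigma e\Delta-t\mathsf A=\mathcal G[g]^{-1}-\kappa_{\sigma e}.
\]
The perturbation series on $\T$ is therefore that of the covariance $\sum_y(\cC_y^<+\cC_y^>)$, with the Wick ordered interaction and the counterterm $-\bar\psi\kappa\psi$ at each site.

Carry out the integrations in the order prescribed in Section \ref{recsec}. Let $o$ be a child of $y$. The outer field $\psi_x$ of $\T_o$ is the sum of the fields with labels $y'\geq y$. By \eqref{Cydef}, it equals $u(x,y)$ times the total field at $y$. So by \eqref{kappadef}, the spin components of $\sum_oQ_o$ cancel the counterterm at $y$, and what is left is the recursion. The species $0$ is never contracted. Its quadratic terms at a given site add up to $\mu[g]$. By the form of $\mathcal U$, they also add up to $U$ times the expectation of the Wick ordered magnetization, which is $U(m-m^0[g])$. This proves the first claim.

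For the second claim, Lemma \ref{limitlemma} $(b)$ shows that both sides of \eqref{ident} are real analytic in $\Delta$ as long as $h(U,\Delta)>0$.
\end{proof}

\section{Asymptotics at weak coupling}\label{asymsec}

\subsection{The mean-field integral}
A change of variables in the definition of $J$ gives the scaling relation (cf.\ \cite{LL})
\begin{align}\label{Jscaling}
J(\lambda x,\lambda y)=J(x,y)-\ln\lambda .
\end{align}
In particular, $J(0,y)=-\ln y$ and $J(x,0)=\ln(\pi e^{-\gamma}/x)$. Let
\[
\Gamma_d(E)=\frac{t^dr(E)^{d+1}}{1+r(E)^2/b},\qquad d=0,1,2,\dots
\]
By \eqref{m0def} and \eqref{g0def}, $I(\Delta,T)=T\sum_\omega\Gamma_0(E)/E$. In particular, $I\leq C\ln(2+1/(\Delta+T))$.

\begin{lemma}\label{Ilemma}
For $0<\Delta+T\leq1$, we have $I(\Delta,T)=N(0)\big(\ln\Theta+J(\Delta,T)\big)+O(\Delta+T)$.
\end{lemma}
\begin{proof}
Since $|N(\epsilon)-N(0)|\leq C\min(1,\epsilon^2)$, the difference $I-N(0)J$ is a constant plus $O(\Delta+T)$. We compute the constant at $T=0$, where $\pi I=\int_0^\infty\Gamma_0(E)E^{-1}d\omega$. Split the integral at $\omega=\delta$, where $\Delta\ll\delta\ll1$, and substitute $\omega=r^{-1}-r$ in the second part. Up to $o(1)$, this gives
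\[
\pi I=\frac bz\ln\frac{2\delta}{\Delta}+\int_0^{1-\delta/2}\frac{(1+r^2)\,dr}{(1-r^2)(1+r^2/b)}
=\frac bz\Big(\ln\frac8\Delta-\frac{b-1}{\sqrt b}\arctan\frac1{\sqrt b}\Big),
\]
in agreement with the value of $\Theta$ in \eqref{THF}.
\end{proof}

\subsection{The second-order term}\label{secondsubsec}

\begin{lemma}\label{secondlemma}
Let $\Delta\in\mathcal J$, $I=I(\Delta,T)$, and $\ell=1+I$. The Taylor series of $M$ in $U$ begins with $2\Delta I+U^2M_2$, where
\[
M_2=-2\alpha\Delta I^2+O(\Delta\ell).
\]
\end{lemma}
\begin{proof}
Up to a sign, the free propagator $\mathcal G[g^0]$ from $x$ to a site at distance $d$ is $G_d(\tau)+\sigma e_xF_d(\tau)$. For even $d$, $G_d$ and $F_d$ are the kernels of $-i\omega\Gamma_d/E$ and $\Delta\Gamma_d/E$. For odd $d$, $G_d$ is the kernel of $\Gamma_d$ and $F_d=0$.

We have $h(U,\Delta)=\Delta-\frac12Um^0[g^0]+O(U^3)$. Through second order, the Hamiltonian in the field $h(U,\Delta)$ is thus the free Hamiltonian in the field $\Delta$ plus the Wick ordered interaction. For $\Delta$ close to $\Delta_1$, Lemma \ref{identlemma} and ordinary perturbation theory show that there is no first-order term and that
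\begin{align}\nonumber
M_2&=\partial_\Delta\,\frac12\sum_dn_d\int_{-\beta/2}^{\beta/2}(G_d^2-F_d^2)^2d\tau\\ \label{M2}
&=2\sum_dn_d\int_{-\beta/2}^{\beta/2}(G_d^2-F_d^2)(G_d\partial_\Delta G_d-F_d\partial_\Delta F_d)\,d\tau,
\end{align}
where $n_0=1$ and $n_d=zb^{d-1}$ count the sites at distance $d$. Both sides are analytic in $\Delta$, so \eqref{M2} holds on all of $\mathcal J$.

In the rest of the proof, $\lesssim$ means at most $C(1+d)t^d$ times. We have
\[
|\Gamma_d|\lesssim\jp E^{-1},\qquad|\Gamma_d'|\lesssim\jp E^{-2},\qquad|\Gamma_d-t^d\Gamma_0|\lesssim E\jp E^{-2}.
\]
The Fourier transforms of $G_d$ and $F_d$ have total variation $\lesssim1$. Summation by parts gives the first of the estimates
\[
|G_d|+|F_d|\lesssim\jp\tau^{-1},\qquad|F_d|\lesssim\Delta\ell,\qquad
|\partial_\Delta F_d|\lesssim\ell,\qquad|\partial_\Delta G_d|\lesssim\Delta\ell\jp\tau .
\]
The others follow by summing absolute values; for the last one with $d$ even, we use that the sum is a sine series and that $|\sin\omega\tau|\leq\min(1,|\omega\tau|)$. Since $\sum_dn_d(1+d)^4t^{4d}<\infty$ and $\Delta\ell^2\leq C$, all terms in \eqref{M2} except $-2G_d^2F_d\partial_\Delta F_d$ contribute $O(\Delta\ell)$.

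For even $d$, the inequality $1-\cos\omega\tau\leq\min(2,\omega^2\tau^2)$ gives
\[
|F_d/\Delta-t^dI|+|\partial_\Delta F_d-t^dI|\lesssim\ln(2+|\tau|).
\]
Parseval's identity gives
\[
\int G_d^2\,d\tau=\frac1\pi\int_0^\infty\Gamma_d(\omega)^2d\omega+O\big((1+d)t^{2d}\min(1,\Delta+T)\big).
\]
The lemma therefore holds with $\alpha=\sum_{d\text{ even}}n_dt^{2d}\pi^{-1}\int_0^\infty\Gamma_d^2\,d\omega$. Summing the geometric series and substituting $\omega=r^{-1}-r$, we obtain \eqref{alphadef}.
\end{proof}

\subsection{Proof of Theorem \ref{stateth}}\label{statesubsec}
Given a small $U>0$, choose $L=2/(N(0)U)$. Then $U$ is smaller than the radius $L^{-2/3}$ by a factor $O(L^{-1/3})$. By \eqref{mbounds}, we have on the boundary of the disc
\[
|M-2\Delta I|\leq CL^{4/5}\Delta,\qquad|M-m^0[g]|\leq CL^{2/3-1/5}\Delta .
\]
The difference $M-m^0[g]$ vanishes to second order at the origin, by Lemmas \ref{cavitylemma} and \ref{secondlemma}. Cauchy's estimates, Lemma \ref{secondlemma}, and the bound $I\leq CL$ now give, uniformly for $\Delta\in\mathcal J$,
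\begin{align}\label{Masym}
M=2\Delta\big(I-\alpha U^2I^2+O(U^{1/5})\big),\qquad
h(U,\Delta)=\Delta-\tfrac12UM+O(U^{6/5}\Delta).
\end{align}
Thus \eqref{state} holds with $h=h(U,\Delta)$ and with $\Delta$ in place of $D$.

We have $h(U,\Delta_1)>1$. If $T<e^{-L}$, then $I\geq2/U-C$ at the left endpoint of $\mathcal J$ by Lemma \ref{Ilemma}, so $h(U,\Delta)<0$ there. If $T\geq e^{-L}$, then $h(U,\Delta)\to0$ as $\Delta\downarrow0$. In either case, $h(U,\cdot)$ takes every value $h\in(0,1]$ on the largest interval $(\Delta',\Delta_1]$ on which it is positive. On this interval $m=M$ by Lemma \ref{identlemma}, so \eqref{Masym} gives $D=\Delta(1+O(U^{6/5}))$. Since $|\Delta\partial_\Delta I|\leq C$, we may replace $\Delta$ by $D$. This completes the proof of Theorem \ref{stateth}.

\subsection{Proof of Theorems \ref{Neelth} and \ref{ratioth}}\label{finalsubsec}
The convex functions $P(U,T,\cdot)$ converge to $P(U,0,\cdot)$ as $T\downarrow0$. Hence Theorem \ref{stateth} also holds for $T=0$ at every $h$ where $P(U,0,\cdot)$ is differentiable. Let $T\geq0$ and set $\Phi(D,T)=1/U+\alpha-I(D,T)$. Since $UI\leq C$, we have $U^2I^2=1+O(U(1+|\Phi|))$, and \eqref{state} becomes
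\[
\frac{h}{UD}=\big(1+O(U)\big)\Phi(D,T)+O(U^{1/5}).
\]
As $h\downarrow0$, we have $D\to\Delta_\AF$. The left-hand side is positive, and it tends to zero if $\Delta_\AF>0$. Consequently,
\begin{align}\label{alt1}
&\Phi(0,T)\geq-CU^{1/5}&&\text{if }\Delta_\AF=0,\\ \label{alt2}
&|\Phi(\Delta_\AF,T)|\leq CU^{1/5}&&\text{if }\Delta_\AF>0,
\end{align}
where $\Phi(0,0)=-\infty$. By Lemma \ref{Ilemma}, \eqref{Jscaling}, and \eqref{alphadef},
\begin{align}\label{PhiJ}
\Phi(D,T)=-N(0)J(D/T_*,T/T_*)+O(D+T)\qquad\text{for }D+T\leq1.
\end{align}
In particular, $\Phi(0,T)=N(0)\ln(T/T_*)+O(T)$.

If $T\leq(1-C'U^{1/5})T_*$ with $C'$ large, then \eqref{alt1} fails, so $\Delta_\AF>0$. The function $\Phi$ is increasing in both variables. If $T\geq(1+C'U^{1/5})T_*$, then \eqref{alt2} therefore fails, so $\Delta_\AF=0$. This proves Theorem \ref{Neelth}.

Finally, let $y=T/T_N$ lie in a compact subset of $[0,1)$ and put $\hat m=\Delta_\AF/T_N$. For small $U$ we have $\Delta_\AF>0$, and \eqref{alt2} shows that $\Delta_\AF+T\leq e^{-c/U}$. By \eqref{alt2}, \eqref{PhiJ}, and Theorem \ref{Neelth}, the number $j=J(\hat m,y)$ is $O(U^{1/5})$. By \eqref{Jscaling}, $J(e^j\hat m,e^jy)=0$. Hence
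\[
\hat m=e^{-j}f_\BCS(e^jy)=f_\BCS(y)+O(U^{1/5}),
\]
which completes the proof of Theorem \ref{ratioth}.

\end{document}
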